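\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ther}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\cp{\mathbf{CP}}
\def\cpbar{\overline{\mathbf{CP}}^{2}}
\def\s{\mathfrak{s}}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\Imag}{Im}

\begin{document}

\title[Genus bounds of Noether type]{Bounds of Noether type on genus and geometric intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Strle's adjunction inequality bounds the genus $g$ of a surface $\Sigma$ of positive self-intersection in a smooth
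four-manifold with $b_2^+=1$ in terms of the intersection form alone. It never gives more than $2g-2\ge[\Sigma]^2$.
We prove a bound that also depends only on the form, and that grows linearly with its rank. Apart from an explicit
list of classes, represented by spheres in rational surfaces, we show that $[\Sigma]^2+\frac3{10}r\le 4g+5$, where
$r$ is what remains of $b_2^-$ when the classes of square $-1$ orthogonal to $\Sigma$ are split off. The coefficient
of $r$ cannot be larger than $1$. For characteristic surfaces we obtain the optimal inequality, for self-intersection
of either sign. A version for $b_2^+=n$ bounds the number of intersection points of $n$ algebraically disjoint surfaces.
\end{abstract}

\maketitle

\section*{Introduction}
The Thom conjecture, proved by Kronheimer and Mrowka \cite{km}, is a special case of a bound that depends only on the
intersection form. Strle \cite{strle} showed that if $X$ is a smooth closed oriented four-manifold with $b_1(X)=0$ and
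$b_2^+(X)=1$, then every embedded surface $\Sigma$ of positive self-intersection satisfies
\begin{equation}\label{strle}
\chi(\Sigma)+[\Sigma]^2\le |c\cdot[\Sigma]|
\end{equation}
for all characteristic vectors $c$ with $c^2>\sigma(X)$. Dai, Ho and Li \cite{dhl} extended this to arbitrary $b_1$, and
Konno \cite{konno} extended Strle's version for several surfaces to more general configurations.

The right-hand side of (\ref{strle}) is never negative. For a class of square $1$, however complicated, the inequality
therefore gives at most $g\ge1$. One can go further with the higher type adjunction inequality of Ozsv\'ath and Szab\'o
\cite{os}, with correction terms \cite{bg}, or with the instanton inequalities of Fr{\o}yshov \cite{froyshov} and Scaduto
\cite{scaduto}. Each of these needs a suitable lattice vector as input, and as far as we know none has been shown to give
a bound that tends to infinity for general classes. For square $1$, the lattice results of Elkies \cite{elkies2} and
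Gaulter \cite{gaulter} lead to $g\ge7$ in very large rank.

We prove a bound that is linear in the rank. Blowing up $X$ away from $\Sigma$ changes the rank and not the genus, so
such blow-ups must be discounted. For a class $\xi$ of positive square let $r(\xi)$ be $b_2^-(X)$ minus the number of
pairs $\pm e$ in $H_2(X)/\text{torsion}$ with $e^2=-1$ and $e\cdot\xi=0$. We call $\xi$ \emph{elementary} if, once these
classes are split off, it is the class of a line or a conic in $\cp^2$, or of a section of an $S^2$-bundle over $S^2$
(see Definition \ref{def}).

\begin{ther}\label{A}
Let $X$ be a smooth closed oriented four-manifold with $b_2^+(X)=1$, and let $\xi$ be a class of positive
self-intersection that is not elementary. If an embedded surface $\Sigma$ of genus $g$ represents $d\xi$, where
$d\ge1$, then
\begin{equation}\label{new}
\chi(\Sigma)+[\Sigma]^2\le \Big(d-\frac12\Big)\xi^2+\frac92-\frac3{20}\,r(\xi).
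\end{equation}
For $d=1$ this reads
\begin{equation}\label{noether}
[\Sigma]^2+\frac3{10}\,r(\xi)\le 4g+5 .
\end{equation}
\end{ther}

Once $r(\xi)>\frac{10}{3}\big((2d-1)\xi^2+9\big)$, inequality (\ref{new}) is stronger than (\ref{strle}) for every
choice of $c$, and the difference is unbounded. Some exception is needed, since sections of $S^2$-bundles are spheres
of arbitrarily large square. It follows from (\ref{noether}) that, up to isometry and blow-up, only finitely many
non-elementary classes of positive square have a representative of a given genus in any manifold with $b_2^+=1$. Strle
proved a finiteness statement of this kind for $b_2^-\le9$.

The model for (\ref{noether}) is algebraic. For a smooth curve $C$ on a rational surface, the condition
$(K+C)^2\ge0$ says that $C^2+b_2^-\le4g+5$; compare \cite{hartshorne,ss}. Plane cubics and hyperelliptic curves give
equality. They show that the numbers $4$ and $5$ in (\ref{noether}) cannot be lowered, and that $\frac3{10}$ cannot be
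raised above $1$. We do not know whether the coefficient $1$ is valid in general. We prove that it is when $r(\xi)\le8$,
and also for characteristic surfaces, where the hypothesis of positive self-intersection can be dropped.

\begin{ther}\label{B}
Let $X$ be a smooth closed oriented four-manifold with $b_1(X)=0$ and $b_2^+(X)=1$. An embedded surface $\Sigma$ of genus
$g$ that is dual to $w_2(X)$ satisfies
$$[\Sigma]^2+b_2^-(X)\le4g+5,$$
whatever the sign of $[\Sigma]^2$. Equality occurs for every odd $g$ and every $b_2^-\ge1$.
\end{ther}

For $[\Sigma]^2\ge0$ this is essentially contained in \cite{os} and \cite{bg}. For negative squares, trading handles
for $S^2\times S^2$ summands \cite{yasuhara} and applying Furuta's theorem \cite{furuta} gives a bound with $8g$ in place
of $4g$.

The rank also controls geometric intersections. For several classes, $r$ is defined by counting the classes of square
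$-1$ that are orthogonal to all of them.

\begin{ther}\label{C}
Let $X$ be a smooth closed oriented four-manifold with $b_2^+(X)=n\ge1$. Let $\Sigma_1,\dots,\Sigma_n$ be embedded
surfaces in general position whose classes $\xi_1,\dots,\xi_n$ are pairwise orthogonal and have positive squares. If the
surfaces have $2N$ intersection points in all, then
$$g(\Sigma_1)+\dots+g(\Sigma_n)+N\ge\frac3{40}\,r(\xi_1,\dots,\xi_n)-\frac54\,n .$$
\end{ther}

For example, there are pairs of orthogonal classes of square $1$ in $2\cp^2\#b\cpbar$, each represented by a sphere,
for which the number of intersection points of any two such spheres grows at least linearly with $b$. The bound of
\cite{strle} gives at most $N\ge1$ for these classes.

The paper has two parts. In Part I we construct a characteristic vector $c$ for which $\xi-c$ can serve as the adjoint
class $K+C$ (Proposition \ref{adjoint}), and we recall the results of \cite{os} to which it will be applied. The
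construction adapts Elkies's theta function argument \cite{elkies1}, and it relies on the recent bound of Meng and Popa
\cite{mp} for multiplicities of theta divisors. Part II contains the genus bounds. It begins with characteristic
surfaces, for which no construction is needed, continues with the main theorem and its sharpness, and ends with
geometric intersections.

\vskip5mm
\centerline{\large\sc Part I: Characteristic vectors}

\section{The setup}
All four-manifolds are smooth, connected and oriented, and $X$ is always closed. Surfaces are closed, connected, oriented
and smoothly embedded. We write $\Lambda$ for the unimodular lattice $H_2(X;\Z)/\text{torsion}$, identified with
$H^2(X;\Z)/\text{torsion}$, and we put $b=b_2^-(X)$ and $\sigma=\sigma(X)$. A vector $c\in\Lambda$ is
\emph{characteristic} if $c\cdot v\equiv v^2\pmod2$ for all $v\in\Lambda$. Such a vector satisfies
$c^2\equiv\sigma\pmod8$, and it is the first Chern class, modulo torsion, of a Spin$^c$ structure.

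Surgery on loops that represent a basis of $H_1(X)/\text{torsion}$ leaves $\Lambda$ unchanged, and the loops can be
chosen to miss any given surfaces. We therefore assume throughout that $b_1(X)=0$.

\begin{defn}\label{def}
Let $b_2^+(X)=n$, and let $\xi_1,\dots,\xi_n\in\Lambda$ be pairwise orthogonal classes of positive square. Their
orthogonal complement, with the sign of the form reversed, is a positive definite lattice of rank $b$. It splits as
$\Z^{b-r}\oplus L_0$, where $L_0$ has no vectors of norm $1$. The rank $r=r(\xi_1,\dots,\xi_n)$ of $L_0$ is the
\emph{reduced rank}.

For a single class $\xi$ we get $\Lambda=\Lambda_0\oplus(b-r)\langle-1\rangle$ with $\xi\in\Lambda_0$, and we call
$(\Lambda_0,\xi)$ the \emph{minimal model} of $\xi$. The class $\xi$ is \emph{elementary} if either $r=0$ and
$\xi^2\in\{1,4\}$, or $r=1$ and there is an $f\in\Lambda_0$ with $f^2=0$ and $f\cdot\xi=1$.
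\end{defn}

A \emph{characteristic covector} of a positive definite integral lattice $L$ is an element $u$ of the dual lattice
$L^*$ with $u\cdot v\equiv v^2\pmod2$ for all $v\in L$. These elements form a coset of $2L^*$.

\section{Theta functions of a unimodular lattice}
Let $L\subset\R^m$ be a positive definite integral unimodular lattice and let $w\in L$ be a characteristic vector. Put
$\psi(x)=\min_{v\in L}|x+v|^2$. We extend the inner product bilinearly to $\C^m$. For $x,y\in\R^m$, $z\in\C^m$ and $\tau$
in the upper half-plane, let
$$\theta_{x,y}(z,\tau)=\sum_{v\in L}\exp\big(\pi i\tau|v+x|^2+2\pi i(v+x)\cdot(z+y)\big).$$
We write $\doteq$ for equality up to a constant factor of modulus $1$. In this sense $\theta_{x,y}$ depends only on $x$
and $y$ modulo $L$. The congruence $|v|^2\equiv v\cdot w\pmod 2$ and Poisson summation give, respectively,
\begin{equation}\label{modular}
\begin{aligned}
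\theta_{x,y}(z,\tau+1)&\doteq\theta_{x,\,x+y+w/2}(z,\tau),\\
\theta_{x,y}(z/\tau,-1/\tau)&\doteq(\tau/i)^{m/2}e^{\pi i z\cdot z/\tau}\,\theta_{y,-x}(z,\tau).
\end{aligned}
\end{equation}
Expand $\theta_{x,y}$ into homogeneous polynomials in $z$. Let $P_{x,y}(z,\tau)$ be the first term that is not
identically zero as a function of $(z,\tau)$, and let $k(x,y)$ be its degree.

\begin{proposition}\label{valence}
Let $G$ be a finite subgroup of $\R^m/L$, let $S=w/2+G$, and let $\bar k$ be the average of $k(x,y)$ over $S\times S$.
Then
$$\frac1{|G|}\sum_{x\in S}\psi(x)\le\frac{m+2\bar k}{12}.$$
\end{proposition}
\begin{proof}
The maps $(x,y)\mapsto(x,x+y+w/2)$ and $(x,y)\mapsto(y,-x)$ permute $S\times S$, and by (\ref{modular}) they preserve
$k$. Fix representatives of the elements of $S$. Choose $z_0\in\C^m$ so that none of the finitely many functions
$f_{x,y}(\tau)=P_{x,y}(z_0,\tau)$ vanishes identically. The terms of lowest degree in (\ref{modular}) give
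$$|f_{x,y}(\tau+1)|=|f_{x,x+y+w/2}(\tau)|,\qquad |f_{x,y}(-1/\tau)|=|\tau|^{m/2+k(x,y)}|f_{y,-x}(\tau)|.$$
The Dedekind function $\eta$ has no zeros, and it satisfies $|\eta(\tau+1)|=|\eta(\tau)|$ and
$|\eta(-1/\tau)|=|\tau|^{1/2}|\eta(\tau)|$. Hence
$$F=\prod_{(x,y)\in S\times S}f_{x,y}\,\eta^{-m-2k(x,y)}$$
is a non-zero holomorphic function whose modulus is invariant under $SL_2(\Z)$.

As $t=\Imag\tau\to\infty$, the defining series gives $f_{x,y}=O(e^{-\pi t\psi(x)})$, while
$|\eta|\sim e^{-\pi t/12}$. If the asserted inequality failed, $F$ would tend to $0$ uniformly as $t\to\infty$. Then
$|F|$ would attain a maximum on the standard fundamental domain, and hence on the half-plane. So $F$ would be constant,
and therefore zero, a contradiction.
\end{proof}

The numbers $k(x,y)$ are multiplicities. The torus $A_\tau=\C^m/(L+\tau L)$ is an abelian variety, principally polarized
by the hermitian form $z\cdot\bar z'/\Imag\tau$, and the zero set of $\theta_{0,0}(\,\cdot\,,\tau)$ is its theta divisor
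$\Theta_\tau$. The function $\theta_{x,y}(z,\tau)$ differs from $\theta_{0,0}(z+\tau x+y,\tau)$ by a nowhere vanishing
factor. Thus $k(x,y)$ is the minimum over $\tau$ of the multiplicity of $\Theta_\tau$ at $\tau x+y$. A principally
polarized abelian variety is \emph{indecomposable} if it is not a polarized product of two of smaller dimension.

\begin{theorem}[Meng--Popa {\cite[Theorem D]{mp}}]\label{mengpopa}
Every point of the theta divisor of an indecomposable principally polarized complex abelian variety of dimension $m$ has
multiplicity at most $(m+1)/2$.
\end{theorem}

\begin{corollary}\label{average}
In the situation of Proposition \ref{valence}, suppose that $L$ is not an orthogonal sum of two non-zero lattices. If
$m=1$, suppose also that $G\ne0$. Then the average of $4\psi$ over $S$ is at most $\frac7{10}m$.
\end{corollary}
\begin{proof}
By Proposition \ref{valence} it suffices to show that $2\bar k\le\frac{11}{10}m$. If $m=1$, then $\Theta_\tau$ is the
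single reduced point $(1+\tau)/2$, so $\bar k=|G|^{-2}\le\frac14$.

Let $m>1$, and choose $\tau$ so that $1,\tau,\tau^2$ are linearly independent over $\Q$. We claim that $A_\tau$ is
indecomposable. A decomposition would give a complex linear projection $\Pi\ne0,1$ of $\C^m$ that is orthogonal for the
hermitian form and preserves $L+\tau L$. For $v\in L$ write $\Pi v=v_0+\tau v_1$ with $v_0,v_1\in L$. Then
$\Pi(\tau v)=\tau v_0+\tau^2v_1$ lies in $L+\tau L$, which forces $v_1=0$. So $\Pi$ preserves $L$ and splits it
orthogonally, contrary to assumption.

Theorem \ref{mengpopa} now gives $2k(x,y)\le m$ if $m$ is even, and $2k(x,y)\le m+1$ if $m$ is odd. The only
indecomposable unimodular lattices of rank less than $12$ are $\Z$ and $E_8$ \cite{kneser}. So in the odd case $m>10$,
and $m+1\le\frac{11}{10}m$.
\end{proof}

\section{Adjoint classes}
The lattice $L_0$ of Definition \ref{def} is usually not unimodular. We get around this by gluing copies of it, using the
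four squares device known as Zarhin's trick. Owens and Strle \cite{ows} use a gluing of this kind to extend Elkies's
theorem.

\begin{lemma}\label{covector}
A positive definite integral lattice $L_0$ of rank $r$ with no vectors of norm $1$ has a characteristic covector of norm
at most $\frac7{10}r$.
\end{lemma}
\begin{proof}
Let $D=\det L_0$. Writing $D-1$ as a sum of four squares gives an integer $4\times4$ matrix $Q$ with $Q^TQ=(D-1)I$. It
acts on $M=L_0^{\oplus4}$ and on $M^*$. Put
$$K=M\oplus M,\qquad L=\{(x,Qx+v)\mid x\in M^*,\ v\in M\}.$$
The product of two elements of $L$ is congruent modulo $\Z$ to $Dx\cdot x'$, which is an integer. So $L$ is integral. It
contains $K$ with index $\det M$, so it is unimodular, and $K\subset L\subset K^*$.

Split $L$ into indecomposable summands $L_j\subset\R^{m_j}$. Let $w$ be a characteristic vector of $L$, let $G=K^*/L$, and
let $G_j$ be the image of $G$ in $\R^{m_j}/L_j$. If $L_j=\Z e$ has rank $1$, then $G_j\neq0$. Indeed, otherwise $e$ would
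pair integrally with $K^*$, and it would be a vector of norm $1$ in $K$.

The function $\psi$ of $L$ is the sum of those of the $L_j$, and the uniform measure on $G$ projects to the uniform
measure on each $G_j$. By Corollary \ref{average} the average of $4\psi$ over $w/2+G$ is at most $\frac7{10}\cdot8r$.
Hence some $u\in w+2K^*$ has $|u|^2\le\frac7{10}\cdot8r$. This is a characteristic covector of $K=L_0^{\oplus8}$, and the
shortest of its eight components is the covector we want.
\end{proof}

\begin{lemma}\label{large}
With the notation of Definition \ref{def}, there is a characteristic vector $c\in\Lambda$ with
$|c\cdot\xi_i|\le\xi_i^2$ for all $i$ and
$$c^2-\sigma\ge\sum_{i=1}^n\frac{(c\cdot\xi_i)^2}{\xi_i^2}+\frac3{10}\,r-n .$$
If $L_0$ is even, then $\frac3{10}$ can be replaced by $1$.
\end{lemma}
\begin{proof}
By Lemma \ref{covector} the lattice $\Z^{b-r}\oplus L_0$ has a characteristic covector $u$ with
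$|u|^2\le b-\frac3{10}r$. If $L_0$ is even we use the zero covector of $L_0$, and get $|u|^2=b-r$.

The orthogonal complement of the $\xi_i$ is primitive in the unimodular lattice $\Lambda$, so $\Lambda$ maps onto its
dual. Any characteristic vector of $\Lambda$ can therefore be changed by an element of $2\Lambda$ into one, $c$, that
restricts to $u$. Adding multiples of the $2\xi_i$ does not affect the restriction, and it achieves
$|c\cdot\xi_i|\le\xi_i^2$. Finally $c^2=\sum(c\cdot\xi_i)^2/\xi_i^2-|u|^2$ and $\sigma=n-b$.
\end{proof}

For small $r$ this vector need not satisfy $c^2>\sigma$. There we use the anticanonical class of a reduced basis, as in
\cite{lili,strle}.

\begin{lemma}\label{small}
Let $n=1$, and suppose that $r\le8$ and $\xi$ is not elementary. Then $\Lambda_0$ has a characteristic vector $\kappa$
with $\kappa^2=9-r$, $\ 0\le\kappa\cdot\xi\le\xi^2$ and $(\xi-\kappa)^2\ge0$.
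\end{lemma}
\begin{proof}
It suffices to find a characteristic $\kappa$ of square $9-r$ such that $\kappa$ and $\xi-\kappa$ lie in the closure of
the component of the positive cone that contains $\xi$. Since $r\le8$, the lattice $\Lambda_0$ is either the hyperbolic
plane or $\langle1\rangle\oplus r\langle-1\rangle$. In the first case $\xi=(p,q)$ in a suitable isotropic basis, with
$p,q\ge2$ because $\xi$ is not elementary, and we take $\kappa=(2,2)$.

In the second case choose a diagonal basis $h,e_1,\dots,e_r$ with $h^2=1$, for which $p=\xi\cdot h$ is positive and as
small as possible. We may write $\xi=ph-\sum q_ie_i$ with $q_1\ge\dots\ge q_r\ge0$. No class of square $-1$ in
$\Lambda_0$ is orthogonal to $\xi$, so $\beta_i=q_i-1\ge0$. Put $\kappa=3h-\sum e_i$. We claim that
$$p-3\ge\sum_{i\le\min(r,3)}\beta_i .$$
For $r\le1$ this holds because $\xi$ is not elementary. For $r=2$ let $v=h-e_1-e_2$, and for $r\ge3$ let
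$v=h-e_1-e_2-e_3$. The reflection in $v$ is an integral isometry that preserves each component of the positive cone. It
sends $h$ to $h+2v$ or $h+v$, respectively, so the minimality of $p$ gives $\xi\cdot v\ge0$. For $r\ge3$ this is the
claim. For $r=2$ we have $v^2=-1$, so $\xi\cdot v\ge1$, which again is the claim.

The claim implies $(p-3)^2\ge\sum\beta_i^2$. This is clear for $r\le3$, and for $3<r\le8$ it follows from
$(\beta_1+\beta_2+\beta_3)^2\ge\beta_1^2+\beta_2^2+7\beta_3^2$. Hence $\xi-\kappa=(p-3)h-\sum\beta_ie_i$ lies in the
required cone.
\end{proof}

\begin{proposition}\label{adjoint}
Let $b_2^+(X)=1$, and let $\xi$ be a non-elementary class of positive square. There is a characteristic vector
$c\in\Lambda$ with
$$c^2>\sigma,\qquad 0\le c\cdot\xi\le\xi^2,\qquad (\xi-c)^2-\sigma\ge\frac3{10}\,r-1 .$$
If $r\le8$ or $L_0$ is even, then $\frac3{10}$ can be replaced by $1$.
\end{proposition}
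\begin{proof}
If $r\le8$, let $c$ be the sum of $\kappa$ and a generator of each of the $b-r$ summands $\langle-1\rangle$. Then
$c^2=\sigma+8$ and $(\xi-c)^2-\sigma=(\xi-\kappa)^2+r-1\ge r-1$.

If $r>8$, take $c$ from Lemma \ref{large}, with the sign chosen so that $p=c\cdot\xi\ge0$. Then $c^2>\sigma$, and
$$(\xi-c)^2-\sigma\ge\xi^2-2p+\frac{p^2}{\xi^2}+\frac3{10}\,r-1=\frac{(\xi^2-p)^2}{\xi^2}+\frac3{10}\,r-1 .$$
When $L_0$ is even the same computation applies with coefficient $1$.
\end{proof}

\section{Seiberg--Witten invariants}
Let $b_1(X)=0$ and $b_2^+(X)=1$. A Spin$^c$ structure $\s$ with first Chern class $c$ has a moduli space of formal
dimension
$$\dim\s=\frac{c^2-\sigma}4-2 .$$
It has two Seiberg--Witten invariants $\SW^\pm(\s)$, one for each component of the positive cone. The conjugate structure
is $\bar\s=\s-c_1(\s)$, and $\SW^+(\bar\s)=\pm\SW^-(\s)$. If $c^2>\sigma$, then the wall crossing formula \cite{km,liliu}
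gives
\begin{equation}\label{wall}
\SW^+(\s)-\SW^-(\s)=\pm1 .
\end{equation}

\begin{theorem}[Ozsv\'ath--Szab\'o {\cite[Theorems 1.1 and 1.6]{os}}]\label{ozsz}
Let $\Sigma\subset X$ be a surface of genus $g\ge1$, and suppose that $[\Sigma]^2-c\cdot[\Sigma]\ge0$ and
$[\Sigma]^2-c\cdot[\Sigma]+2\dim\s>2g-2$.
\begin{enumerate}
\item[(a)] If $[\Sigma]^2>0$, then the invariant of $\s$ for the component containing $[\Sigma]$ is zero.
\item[(b)] For any value of $[\Sigma]^2$, the structures $\s$ and $\s-\mathrm{PD}[\Sigma]$ have the same invariant for
each component.
\end{enumerate}
\end{theorem}

We will use part (a) in the following form.

\begin{corollary}\label{higher}
Let $\Sigma\subset X$ be a surface of genus $g$ with $[\Sigma]^2>0$, and let $c$ be a characteristic vector with
$c^2>\sigma$ and $|c\cdot[\Sigma]|\le[\Sigma]^2$. Then
$$4g+4\ge2\big([\Sigma]^2-|c\cdot[\Sigma]|\big)+c^2-\sigma .$$
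\end{corollary}
\begin{proof}
Inequality (\ref{strle}) gives $g\ge1$. By (\ref{wall}), one of the two invariants of a Spin$^c$ structure with Chern
class $c$ is non-zero. Orient $\Sigma$ so that its class lies in the corresponding component. Theorem \ref{ozsz}(a) then
gives $[\Sigma]^2-|c\cdot[\Sigma]|+2\dim\s\le2g-2$, which is the assertion.
\end{proof}

\vskip5mm
\centerline{\large\sc Part II: Genus bounds}

\section{An example: characteristic surfaces}\label{characteristic}
The simplest case is that of a characteristic surface, since then we can take $c=[\Sigma]$. Part (b) of Theorem
\ref{ozsz} allows us to treat all self-intersections at once.

\begin{proof}[Proof of Theorem \ref{B}]
Since $\sigma=1-b$, we must show that $[\Sigma]^2-\sigma\le4g+4$, and we may assume that $[\Sigma]^2>\sigma$. Choose $\s$
with $c_1(\s)=\mathrm{PD}[\Sigma]$ in $H^2(X;\Z)$. Then $\s-\mathrm{PD}[\Sigma]=\bar\s$.

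Suppose that $g\ge1$ and $\dim\s>g-1$. Theorem \ref{ozsz}(b) gives
$$\SW^+(\s)=\SW^+(\bar\s)=\pm\SW^-(\s).$$
So the two invariants of $\s$ have the same parity, which contradicts (\ref{wall}). Hence $\dim\s\le g-1$, and this is the
required inequality.

If $g=0$, then adding a trivial handle and applying the case just proved gives $[\Sigma]^2-\sigma=8$. This is impossible,
because a characteristic sphere satisfies $[\Sigma]^2\equiv\sigma\pmod{16}$ \cite{kervaire}. The cases of equality are
constructed in Section \ref{constructions}.
\end{proof}

\section{The main theorem}
For a general class, the vector of Proposition \ref{adjoint} takes the place of $[\Sigma]$.

\begin{theorem}\label{main}
Let $b_2^+(X)=1$, and let $\xi$ be a non-elementary class of positive self-intersection and reduced rank $r$. The genus $g$
of any surface representing $d\xi$, where $d\ge1$, satisfies
$$g\ge\binom d2\xi^2+\max\Big\{1,\ \frac14\Big(\xi^2+\frac3{10}\,r-5\Big)\Big\}.$$
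If $r\le8$ or $L_0$ is even, then $\frac3{10}$ can be replaced by $1$.
\end{theorem}
\begin{proof}
Take $c$ from Proposition \ref{adjoint} and put $p=c\cdot\xi$. Since $0\le dp\le d^2\xi^2$, Corollary \ref{higher}
applies, and
\begin{align*}
4g+4&\ge2d(d-1)\xi^2+2d(\xi^2-p)+c^2-\sigma\\
&\ge2d(d-1)\xi^2+\big[\,2(\xi^2-p)+c^2-\sigma\,\big].
\end{align*}
The expression in brackets is at least $8$, because $p\le\xi^2$ and $c^2-\sigma$ is a positive multiple of $8$. This
gives the first term of the maximum. The same expression equals $\xi^2+(\xi-c)^2-\sigma$, which is at least
$\xi^2+\frac3{10}r-1$. This gives the second term. The last assertion follows in the same way from the last assertion of
Proposition \ref{adjoint}.
\end{proof}

Substituting $\chi(\Sigma)=2-2g$ and $[\Sigma]^2=d^2\xi^2$ turns the second of these two bounds into (\ref{new}). This
proves Theorem \ref{A}.

\begin{remark}
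(a) Strle \cite{strle} obtains $g>\binom d2\xi^2$ when $\xi$ is characteristic, $H_1(X)=0$ and $\sigma<0$. Theorem
\ref{main} gives this for every non-elementary class.\\
(b) Theorem \ref{B}, and the cases of Theorem \ref{main} with coefficient $1$, do not depend on Theorem \ref{mengpopa}.
\end{remark}

\begin{corollary}\label{finite}
Fix $g$, and consider all non-elementary classes of positive square that are represented by a surface of genus at most $g$
in some closed four-manifold with $b_2^+=1$. Their minimal models $(\Lambda_0,\xi)$ fall into finitely many isometry
classes.
\end{corollary}
\begin{proof}
By (\ref{noether}) both $\xi^2$ and $r$ are bounded. The determinant of $L_0$ is the square of the primitive class of which
$\xi$ is a multiple, so it is bounded too. There are only finitely many definite integral lattices of bounded rank and
determinant. Finally, $\Lambda_0$ lies between $\Z\xi\oplus(-L_0)$ and its dual, which leaves finitely many choices.
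\end{proof}

\section{Geometric constructions}\label{constructions}
Let $g\ge1$ be odd and let $b\ge1$. Take a plane curve of degree $g+2$ that has an ordinary point of multiplicity $g$ and
is smooth elsewhere. Blow up this point and $b-1$ further points of the curve. The proper transform is a smooth surface
in $\cp^2\#b\cpbar$ of genus $\binom{g+1}2-\binom g2=g$. Its class is
$$\xi_{g,b}=(g+2)h-ge_1-e_2-\dots-e_b,\qquad \xi_{g,b}^2=4g+5-b .$$
All coefficients are odd, so the surface is characteristic, and it gives equality in Theorem \ref{B}. This completes the
proof of that theorem.

Now let $b\le4g+4$, so that the square is positive. A characteristic class pairs oddly with every class of square $-1$
and evenly with every class of square $0$. Thus $r(\xi_{g,b})=b$, and $\xi_{g,b}$ is not elementary. The classes with $b=1$
show that the coefficient $4$ in (\ref{noether}) cannot be lowered, and the plane cubic shows the same for the constant
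$5$. Each $\xi_{g,b}$ shows that the coefficient of $r$ cannot exceed $1$.

Resolving the intersections of $d$ copies of a torus in the class $\xi=\xi_{1,b}$, as in \cite{strle}, gives a
representative of $d\xi$ of genus $\binom d2\xi^2+1$. So Theorem \ref{main} is attained for every $d$. The classes of
square $1$ show that linear growth in the rank is the correct order.

\begin{corollary}
Let $R(g)$ be the largest reduced rank of a class of positive square that is represented by a surface of genus $g$ in a
closed four-manifold with $b_2^+=1$. Then
$$4g\le R(g)\le\tfrac{40}3(g+1).$$
\end{corollary}
\begin{proof}
The upper bound follows from (\ref{noether}), since elementary classes have $r\le1$. For odd $g$ the class
$\xi_{g,4g+4}$ gives $R(g)\ge4g+4$. Adding a trivial handle gives the lower bound for even $g\ge2$.
\end{proof}

\begin{remark}
The natural guess is that $[\Sigma]^2+r\le4g+5$ for every non-elementary class. We have not proved this, and it cannot be
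deduced from Corollary \ref{higher} alone. The shorter Leech lattice $O_{23}$ has no vectors of norm $1$, and its shortest
characteristic vectors have norm $15$ \cite{elkies2}. If $\xi^2=1$ and $L_0=O_{23}^{\oplus m}$, then the best that
Corollary \ref{higher} gives is $4g+4\ge8m=\frac8{23}r$. So no choice of $c$ can raise the coefficient $\frac3{10}$ beyond
$\frac8{23}<0.35$.
\end{remark}

\section{Geometric intersections of surfaces}
For several surfaces we use the twisted correction terms of Behrens and Golla in place of Theorem \ref{ozsz}. They define
an invariant $\delta(Y,\mathfrak t)$ of a closed three-manifold with a torsion Spin$^c$ structure, with the following
properties \cite[Theorem 1.1 and Sections 3 and 6]{bg}. It is additive under connected sum. For the product of a circle
and a surface of genus $g$, with its unique torsion Spin$^c$ structure, it equals $8\lceil g/2\rceil$. If $(Z,\s)$ is a
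compact negative semi-definite Spin$^c$ four-manifold with boundary $(Y,\mathfrak t)$, then
\begin{equation}\label{bgineq}
c_1(\s)^2+b_2^-(Z)\le\delta(Y,\mathfrak t).
\end{equation}

\begin{proof}[Proof of Theorem \ref{C}]
As in \cite{strle}, two intersection points of opposite sign can be removed by adding a handle to one of the two surfaces.
We thus obtain disjoint surfaces in the classes $\xi_i$, whose genera $g_i$ add up to $\sum g(\Sigma_i)+N$.

Let $c$ be the vector of Lemma \ref{large}, so that $c^2-\sigma\ge\frac3{10}r-n$. Blow up $\xi_i^2$ points on the $i$th
surface, for each $i$. This gives a manifold $\widehat X$ containing disjoint surfaces $F_i$ of square zero, whose classes
are linearly independent. We have $|c\cdot\xi_i|\le\xi_i^2$ and $c\cdot\xi_i\equiv\xi_i^2\pmod2$. Hence we can add the
exceptional classes to $c$, each with a suitable sign, to get a characteristic vector $\hat c$ with
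$\hat c\cdot[F_i]=0$ for all $i$. It satisfies $\hat c^2-\sigma(\widehat X)=c^2-\sigma$.

Join the $F_i$ by $n-1$ arcs, and let $Z$ be the complement of an open regular neighborhood of the resulting connected
set. Its boundary is the connected sum of the $F_i\times S^1$. The image of $H_2(Z;\R)$ in $H_2(\widehat X;\R)$ is the
orthogonal complement of the $n$-dimensional isotropic subspace spanned by the $[F_i]$. Since $b_2^+(\widehat X)=n$, the
manifold $Z$ is negative semi-definite, with $b_2^-(Z)=-\sigma(\widehat X)$.

The class $\hat c$ vanishes in the real cohomology of the removed neighborhood. A Spin$^c$ structure with this Chern class
is therefore torsion on $\partial Z$, and its restriction to $Z$ has square $\hat c^2$. Now (\ref{bgineq}) gives
$$\frac3{10}\,r-n\le c^2-\sigma\le\sum_{i=1}^n8\lceil g_i/2\rceil\le4\sum_{i=1}^ng_i+4n,$$
which is the assertion.
\end{proof}

\subsection{Examples}
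Let $L$ be a positive definite unimodular lattice of rank $b>0$ with no vectors of norm $1$. The form
$2\langle1\rangle\oplus(-L)$ is odd and indefinite, so it is the intersection form of $X=2\cp^2\#b\cpbar$. Let $\xi_1$ and
$\xi_2$ generate the two summands $\langle1\rangle$. They are primitive and not characteristic, so each is represented by
an embedded sphere, by a theorem of Wall \cite{wall}. Here $r(\xi_1,\xi_2)=b$, and Theorem \ref{C} shows that any two such
spheres in general position have
$$2N\ge\frac3{20}\,b-5$$
intersection points. The lower bound for $N$ in \cite{strle} is $2-\frac12\,c\cdot(\xi_1+\xi_2)$, for suitable
characteristic vectors with $c\cdot\xi_i\ge0$. Since $c\cdot\xi_i$ is odd, that bound is at most $1$.

The order of growth in Theorem \ref{C} is correct for every $n$. Add $n-1$ summands $\cp^2$, with a line in each, to the
rational surface that carries $\xi_{g,4g+4}$. This gives $n$ disjoint surfaces of total genus $g$ with $r=4g+4$.

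\begin{remark}
It would be interesting to know whether $\frac3{40}$ can be replaced by $\frac14$ in Theorem \ref{C}.
\end{remark}

\end{document}
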